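\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{notethm}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{notethm}
\newtheorem*{notethm}{}

\newcommand\RR{{\mathbb R}}
\newcommand\RE{\textsc{Random-Edge}}
\newcommand\eps{\varepsilon}
\newcommand\jj{{\mathbf j}}

\begin{document}

\title{Polytopes With Long Random-Edge Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct $d$-polytopes with $n$ facets on which the \RE\ simplex
  algorithm needs $(n/Cd^2)^{d/20}$ pivots with high probability, and
  $d$-dimensional dual zonotopes with $n$ zones on which it needs
  $(n/Cd^2)^{d/10}$. In fixed dimension only linear lower bounds were known.
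  For fixed~$d$ our bounds are optimal up to a constant factor in the exponent.
\end{abstract}

\keywords{Simplex algorithm, Random-Edge, fixed dimension, deformed products,
zonotopes, hyperplane arrangements}
\subjclass[2020]{52B12, 52B55, 52C35, 90C05}
\maketitle

\section{Introduction}

For fixed $d$, a $d$-polytope with $n$ facets has $O(n^{\lfloor d/2\rfloor})$
vertices \cite{McM}, and a $d$-dimensional dual zonotope with $n$ zones has
$O(n^{d-1})$. The simplex algorithm can be made to visit that many. On polytopes
this was shown by Klee \& Minty \cite{KM} for Dantzig's rule, and by Amenta \&
Ziegler \cite{AZ} for the shadow vertex rule. On dual zonotopes, which are the
setting of Koltun's ``arrangement method'' for linear programming
(see~\cite{HM}), R\"orig, Witte \& Ziegler \cite{RWZ} found $2$D-shadows with
$\Theta(n^{d-1})$ vertices.

These examples are delicate, however: the long path passes many improving edges
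that would skip most of it. The simplest rule that tries to profit from this is
\RE, which at each vertex follows an improving edge chosen uniformly at random.
It solves the Klee--Minty cubes in $\Theta(d^2)$ expected steps \cite{GHZ,BP}.

For $d=3$, Kaibel, Mechtel, Sharir \& Ziegler \cite{KMSZ} showed that the worst
case of \RE\ is asymptotically between $1.3473\,n$ and $1.4943\,n$. For $d=4$,
Gillmann \cite{Gil} proved that it takes $O(n)$ steps on dual cyclic polytopes,
although these have quadratically many vertices. The general upper bound of
G\"artner \& Kaibel \cite{GK} saves a factor of order $\sqrt d$ over the number
of vertices. For fixed $n-d$ see \cite{GSTVW,Mil}.

Superpolynomial lower bounds were first obtained for abstract objective functions
on $d$-cubes, by Matou\v sek \& Szab\'o \cite{MS}, and later improved to
$2^{\Omega(\sqrt{d\log d})}$ by Hansen \& Zwick \cite{HZ}. For linear programs,
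Friedmann, Hansen \& Zwick \cite{FHZ} proved the bound $2^{\Omega(n^{1/4})}$. In
all these constructions the dimension grows with~$n$. We know of no superlinear
lower bound in any fixed dimension.

\begin{prob}
  How many pivots can \RE\ take on a $d$-polytope with $n$ facets if $d$ is
  fixed? Is the expected number $O(n)$, or at least bounded by a polynomial whose
  degree does not depend on~$d$?
\end{prob}

We show that the degree grows linearly with~$d$. Throughout, $C=10^6$.

\begin{thm}\label{thm:poly}
  For $d\ge16$ and $n\ge Cd^2$ there is a simple $d$-polytope with at most $n$
  facets, with a linear objective function and a starting vertex, on which \RE\
  takes at least
  \[
  \Big(\frac{n}{Cd^2}\Big)^{d/20}
  \]
  pivots with probability at least $1-e^{-\sqrt n/250}$. The linear program has
  encoding length polynomial in~$n$.
\end{thm}

Counting vertices gives the upper bound $n^d$. Hence the worst case of \RE\ is
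$n^{\Theta(d)}$ for large $n$, both in fixed dimension and in the whole range
$n\ge d^{2+\eta}$, for any fixed $\eta>0$. In contrast, Kalai's recursive
randomized rule \cite{Kal} needs only $n^{O(\sqrt d)}$ expected steps. Our
construction yields $\Omega(n^{3/2})$ pivots in dimension~$16$, and $\Omega(n^2)$
in dimension~$26$. The choice $n=2Cd^2$ gives $2^{\Omega(\sqrt n)}$, which also
improves the bound of~\cite{FHZ}.

The construction really lives in a hyperplane arrangement. Thus it also shows
that random pivots do not repair the arrangement method.

\begin{notethm}[Theorem~\ref{thm:poly}$^*$]
  For $d\ge9$ and $n\ge Cd^2$ there is a $d$-dimensional dual zonotope with at
  most $n$ zones, with a linear objective function and a starting vertex, on
  which \RE\ takes at least $(n/Cd^2)^{d/10}$ pivots with probability at least
  $1-e^{-\sqrt n/250}$.
\end{notethm}

Two ideas are borrowed. From \cite{FHZ} we take the plan of simulating a counter
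whose high digits are protected by long sequences of pivots that are undone again
and again before they can be completed. From the deformed products of \cite{AZ}
and the zig-zag arrangements of \cite{RWZ} we take the way in which one family of
hyperplanes dictates the objective function of the next.

The gadgets of \cite{FHZ} store one bit each, and they use more dimensions the
more reliable they have to be. The main new ingredient here is a \emph{ratchet}
of constant dimension, which stores a digit with arbitrarily many values and is
as reliable as we wish. It is described in Section~\ref{sec:ratchet}. In
Section~\ref{sec:main} we assemble ratchets into a counter and prove both
theorems.

\section{Basics}

All objective functions are to be maximized. A \emph{dual zonotope} with $n$
zones is a polytope $\{x:\sum_{i=1}^n|a_ix|\le1\}$, where the hyperplanes
$a_ix=0$ are distinct. Its proper faces span the cones of this hyperplane
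arrangement; see \cite[Sect.~2]{RWZ}.

\subsection{Grids}

Let $E$ be an affine space of dimension~$D$. A \emph{grid} in $E$ consists of $D$
\emph{families} $t$ of affine functions $\xi_{t,0},\dots,\xi_{t,N_t}$, with
$N_t\ge1$, such that the \emph{box}
\[
B=\{y\in E:\ \xi_{t,0}(y)\ge0\ge\xi_{t,N_t}(y)\text{ for all }t\}
\]
is non-empty and bounded, and $\xi_{t,0}>\xi_{t,1}>\dots>\xi_{t,N_t}$ holds on
$B$ for every~$t$. A \emph{state} $\jj$ assigns a \emph{position}
$j_t\in\{0,\dots,N_t\}$ to each family. A \emph{move} takes one family \emph{up}
or \emph{down} by one position.

\begin{lem}\label{lem:grid}
  For each state $\jj$ the functions $\xi_{t,j_t}$ have a unique common zero
  $y(\jj)$, and it lies in~$B$. The points obtained by varying a single position
  lie on a line, in the order of their positions.
\end{lem}

\begin{proof}
  Call a state regular if the first assertion holds for it. At a point of $B$ at
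  most one inequality of each family is tight, so any vertex of $B$ yields a
  regular state. Let $\jj$ be regular, fix $t$, and consider the line on which
  $\xi_{s,j_s}$ vanishes for all $s\ne t$. It meets $B$ in a bounded segment. If
  an inequality of a family $s\neq t$ is tight somewhere on this segment, then it
  is the one given by $\xi_{s,j_s}$, so it is tight on the whole line. Hence the
  segment is cut out by the family $t$: the function $\xi_{t,0}$ vanishes at one
  end, and $\xi_{t,N_t}$ at the other. By the ordering, each $\xi_{t,i}$
  increases strictly from the first end to the second and has a zero on the
  segment, and these zeros appear in the order of~$i$. So changing one position
  preserves regularity.
\end{proof}

Note that $\xi_{t,j_t}$ becomes positive during an up-move of $t$, and negative
during a down-move.

\subsection{Polytopes and dual zonotopes from grids}

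A \emph{grid function} is a function on $B$ of the form
\begin{equation}\label{eq:gridfn}
  \Phi=\ell-\sum_t\sum_{0<i<N_t}\lambda_{t,i}\max(\xi_{t,i},0),
  \qquad \ell\text{ affine},\quad\lambda_{t,i}\ge0 .
\end{equation}
The \emph{gain} of a move from $\jj$ to $\jj'$ is $\Phi(y(\jj'))-\Phi(y(\jj))$.
The move is \emph{good} if its gain is positive, and \emph{bad} if it is
negative.

\begin{lem}\label{lem:real}
  Let a grid and a grid function be given, and let $n=\sum_t(N_t+3)$. There are a
  simple $2D$-polytope with at most $n$ facets and a $(D+1)$-dimensional dual
  zonotope with at most $n$ zones, each with a linear objective function and with
  a vertex $v(\jj)$ for every state, such that the following holds.
  \begin{enumerate}
  \item[(i)] Every improving edge at $v(\jj)$ leads to a vertex $v(\jj')$, where
    $\jj'$ arises from $\jj$ by a move. Each family has at most one such edge.
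  \item[(ii)] All good moves give improving edges, and no bad move does.
  \end{enumerate}
  For rational data, the polytope and its objective function have encoding length
  polynomial in that of the data.
\end{lem}

\begin{proof}
  Add a small positive number to all $\lambda_{t,i}$, so that good moves stay
  good and bad moves stay bad. By Cramer's rule, a number of polynomial length
  will do. So we may assume that $\lambda_{t,i}>0$. Since $\Phi$ is concave,
  Lemma~\ref{lem:grid} shows that each family has at most one good move. We
  arrange that the improving edges at $v(\jj)$ are exactly the good moves.

  \emph{The polytope.} For $1\le f\le N_t$ let
  $\psi_{t,f}=-\sum_{0<i<f}\lambda_{t,i}\xi_{t,i}$, and let
  $\psi_t=\min_f\psi_{t,f}$. On $B$ the minimum is attained by $f$ exactly where
  $\xi_{t,f-1}\ge0\ge\xi_{t,f}$, and we have $\Phi=\ell+\sum_t\psi_t$. Choose $M$
  larger than all values of $|\psi_t|$ on $B$, and set
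  \[
  P=\{(y,z)\in B\times\RR^D:\ -M\le z_t\le\psi_{t,f}(y)\text{ for all }t,f\},
  \]
  with the objective function $\ell(y)+\sum_tz_t$. The family $t$ contributes
  $N_t+3$ inequalities, and at each point of $P$ at most two of them are tight.
  So $P$ is a simple $2D$-polytope. Let $v(\jj)$ be the point over $y(\jj)$ with
  $z_t=\psi_t$ for all~$t$. It is a vertex with objective value $\Phi(y(\jj))$.
  Each family accounts for two of its $2D$ edges. These are given by the two
  moves, except that for $j_t\in\{0,N_t\}$ the missing move is replaced by an
  edge on which only $z_t$ changes. That edge is not improving.

  \emph{The dual zonotope.} Identify $E$ with $\RR^D$, and extend $\Phi$ to $E$ by
  \eqref{eq:gridfn}. Write
  $-\Phi=\ell'+\frac12\sum_t\sum_{0<i<N_t}\lambda_{t,i}|\xi_{t,i}|$ with
  $\ell'$ affine. As $B$ is bounded, the linear parts of the functions
  $\xi_{t,0}$ and $-\xi_{t,N_t}$ positively span the dual space. So there are
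  positive numbers $\mu_t,\mu'_t$, all as large as we like, for which
  $\sum_t(\mu_t\xi_{t,0}-\mu_t'\xi_{t,N_t})-\ell'$ is constant. The function
  \[
  h=\sum_t\Big(\mu_t|\xi_{t,0}|+\mu_t'|\xi_{t,N_t}|
  +\tfrac12\sum_{0<i<N_t}\lambda_{t,i}|\xi_{t,i}|\Big)
  \]
  agrees up to a constant with
  $-\Phi+2\sum_t\big(\mu_t\max(-\xi_{t,0},0)+\mu'_t\max(\xi_{t,N_t},0)\big)$.
  Homogenize $h$ with a new coordinate $y_0$, and maximize $y_0$ over the dual
  zonotope $\{h\le1\}\subset\RR^{D+1}$. Let $v(\jj)$ be its vertex on the ray
  through $(1,y(\jj))$; it has the objective value $1/h(y(\jj))$. The point
  $y(\jj)$ lies on exactly $D$ hyperplanes. Each of the $2D$ edges of the
  arrangement at this point either is a move or leaves~$B$. If the $\mu_t,\mu_t'$
  are large, then $h$ increases along the edges that leave $B$, so these are not
  improving.
\end{proof}

\subsection{Schedules}

Fix one of the two polytopes of Lemma~\ref{lem:real} and a starting state. A
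\emph{schedule} is an infinite sequence of families. When it is the \emph{turn}
of a family, the family follows its improving edge if it has one; this is a
\emph{pivot}. If the terms of the schedule are independent and uniformly
distributed, then by (i) the pivots are those of \RE.

Let $\#_t$ denote the number of turns of $t$ in a given time interval. Fix an
integer $G$ and a word $Q$, that is, a finite sequence of families, of length at
most $G/3$. A schedule is \emph{fair from time $\tau$} if
\begin{enumerate}
\item[(F1)] $\#_s\le1.1\,\#_t+G$ holds for all families $s,t$ and all intervals
  that start at~$\tau$, and
\item[(F2)] some interval that starts at $\tau$ contains $Q$ as a subsequence and
  has $\#_s\le G$ for all~$s$.
\end{enumerate}

\begin{lem}\label{lem:fair}
  For any stopping time $\tau$, the probability that the random schedule is not
  fair from $\tau$ is at most $D^2\,1.05^{-G/2}$.
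\end{lem}

\begin{proof}
  Let $q=1.05$, so that $q+q^{-1.1}<2$. For $s\ne t$, the quantity
  $q^{\#_s-1.1\#_t}$ is a positive supermartingale that starts at~$1$. So the
  exponent ever exceeds $G$ with probability at most $q^{-G}$. Next, match $Q$
  greedily, and let $\#_Q$ count the matched letters. Until the match is
  complete, $q^{\#_s-1.1\#_Q}$ is also a supermartingale, whether or not the next
  letter of $Q$ is~$s$. If $\#_s>G$ at completion, then the exponent exceeds
  $G/2$. Now sum over the $D(D-1)+D$ cases.
\end{proof}

\section{Ratchets}\label{sec:ratchet}

A ratchet consists of three \emph{guards} and a \emph{reset}. Its value is a
weighted average of numbers contributed by the guards. To raise the value, all
three guards have to make a long march, during which their weights change only by
a factor of two. In the final step of its march a guard becomes almost
weightless. As long as one guard stays behind, the others gain next to nothing,
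so a very weak signal suffices to send them back.

Fix integers $m\ge3$, $L\ge1$ and $K\ge10^4$. For $0\le w<m$ and $0\le q<L$ we
define weights
\[
\delta_{wL+q}=K^{-w}\Big(1-\frac q{2L}\Big),\qquad\text{and}\qquad
\delta_{mL}=K^{-m}.
\]
A ratchet has variables $\rho,y_0,y_1,y_2,y_3$ and four families,
\begin{align*}
  \text{guard }i\in\{1,2,3\}:&\quad \xi_{i,p}=\delta_p\rho-y_i &&(0\le p\le mL),\\
  \text{reset}:&\quad \xi_{0,r}=y_0-30mr\rho &&(0\le r\le 2mL).
\end{align*}
They are ordered as required wherever $\rho>0$. The reset is \emph{off} if $r=0$,
and \emph{on} otherwise. The moves of a guard between the positions $wL$ and
$(w+1)L$ form \emph{stage}~$w$. Let
\[
\varphi(\delta)=\sum_{v=1}^m\min(\delta,K^{-v})\qquad\text{and}\qquad
\Psi=\sum_{i=1}^3\rho\,\varphi(y_i/\rho).
\]
Since $\min(y_i,K^{-v}\rho)=K^{-v}\rho-\max(\xi_{i,vL},0)$, and $\xi_{i,mL}\le0$
on the box, $\Psi$ has the form \eqref{eq:gridfn}. For
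$K^{-w-1}\le\delta\le K^{-w}$ we have
\begin{equation}\label{eq:phi}
  \varphi(\delta)=w\delta+\beta_w,\qquad\text{where}\quad
  K^{-w-1}\le\beta_w=\sum_{v=w+1}^mK^{-v}\le2K^{-w-1}.
\end{equation}

Consider positions $p_1,p_2,p_3,r$ and real numbers
$\sigma_1,\sigma_2,\sigma_3,u$, which we call \emph{prices}. The \emph{value} of
the ratchet is
\begin{equation}\label{eq:F}
  F=\frac{\sum_{i}\big(\varphi(\delta_{p_i})+\sigma_i\delta_{p_i}\big)+30mr\,u}
  {\sum_{i}\delta_{p_i}+30mr}.
\end{equation}
Put $\Lambda_0=(u-F)\xi_{0,r}$, and for $i=1,2,3$ put
\[
\Lambda_i=\rho\,\varphi(y_i/\rho)+(\sigma_i-F)y_i
-\big(\varphi(\delta_{p_i})+(\sigma_i-F)\delta_{p_i}\big)\rho .
\]
By the definition of $F$,
\begin{equation}\label{eq:sum}
  \sum_{i=0}^3\Lambda_i=\Psi+\sum_{i=1}^3\sigma_iy_i+uy_0-F\sum_{i=0}^3y_i .
\end{equation}
Each $\Lambda_i$ vanishes on the current hyperplane of its family. Along a move
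of guard $i$ in stage $w$ we have $\Lambda_i=(F-w-\sigma_i)\xi_{i,p_i}$,
by~\eqref{eq:phi}. So if we impose $\sum y_i=1$ and maximize
$\Psi+\sum\sigma_iy_i+uy_0$, then
\begin{equation}\label{eq:rule}
  \text{the gain of an up-move has the sign of }
  \begin{cases}
    F-w-\sigma_i&\text{for guard $i$ in stage $w$,}\\
    u-F&\text{for the reset,}
  \end{cases}
\end{equation}
and the gain of a down-move has the opposite sign. Rule \eqref{eq:rule} will
remain valid in the full construction, with prices that depend on the state.

The ratchet \emph{shows the digit} $w\in\{0,\dots,m\}$ if the reset is off,
$\lfloor\min_ip_i/L\rfloor=w$, and no guard is beyond $(w+1)L$. In this case
$p_i-wL$ is the \emph{offset} of guard~$i$.

\begin{lem}\label{lem:ratchet}
  Assume \eqref{eq:rule}, and let $|\sigma_i|\le\frac1{100}$ for all~$i$.
  \begin{enumerate}
  \item[(a)] If the ratchet shows $w$, then $|F-w|<\frac14$, and every move that
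    takes a guard out of $[wL,(w+1)L]$ is bad.
  \item[(b)] If it shows $w<m$ and $|\sigma_i|\le\frac1{4K}$ for all $i$, then
    the up-moves in stage $w$ are good and the down-moves are bad.
  \item[(c)] Suppose that it shows $w<m$ with all offsets less than $L$, that one
    $\sigma_i$ is within $\frac1{4K}$ of $-\frac{30}K$, and that the other two
    are within $\frac1{4K}$ of~$0$. Then for these other two guards the
    down-moves in stage $w$ are good and the up-moves are bad.
  \item[(d)] For $u\in\{m+1,m+2\}$ the up-moves of the reset are good and its
    down-moves are bad. For $u=-1$ it is the other way round. In all three cases
    $|F-u|<\frac14$ if the reset is on. If it is on and $u=-1$, then the
    down-moves of the guards are good and their up-moves are bad.
  \end{enumerate}
\end{lem}

\begin{proof}
  If the ratchet shows $m$, then $|F-m|\le\frac1{100}$. If it shows $w<m$, then
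  \[
  F-w=\frac{3\beta_w+\sum_i\sigma_i\delta_{p_i}}{\sum_i\delta_{p_i}} .
  \]
  All three weights are at most $K^{-w}$, and those of the guards with offset
  less than $L$ exceed $\frac12K^{-w}$. So
  $\frac1K\le3\beta_w/\sum_i\delta_{p_i}\le\frac{12}K$, which yields (a) and (b).
  In the situation of (c) this quotient is at most $\frac4K$, and each guard
  carries at least a fifth of the total weight. Hence
  $F-w\le\frac4K-\frac6K+\frac1{4K}<-\frac1{4K}$, as required.

  For (d), note that $0\le\varphi(\delta)/\delta\le m$. So $F$ is a weighted
  average of a number in $[-\frac1{100},m+\frac1{100}]$, with positive weight at
  most~$3$, and of $u$, with weight $30mr$. This determines the sign of $u-F$,
  and for $r\ge1$ it gives $|F-u|\le3(m+3)/30m\le\frac15$. For $u=-1$ we then
  have $F<-\frac34<w+\sigma_i$ in every stage~$w$.
\end{proof}

\section{Polytopes with Random-Edge Paths of Length $n^{\Omega(d)}$}
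\label{sec:main}

Both theorems come from the following construction, whose constants are made
explicit in Theorem~\ref{thm:summary}.

\begin{thm}\label{thm:main}
  For $b\ge1$ and any positive multiple $m$ of $3$, there is a grid with $5b+3$
  families and $O(b^2m^2)$ hyperplanes, together with a grid function, on which
  \RE\ takes more than $(m/3)^b$ pivots with high probability.
\end{thm}

\subsection{Geometric intuition}

We build a counter from $b$ ratchets. Left alone, a ratchet runs forward, by
Lemma~\ref{lem:ratchet}(b). To hold it, we give a slightly negative price to each
of its guards in turn. By Lemma~\ref{lem:ratchet}(c), every guard is then pushed
back for two thirds of the time.

These ticks come from a \emph{clock}. This is one long family of almost parallel
hyperplanes, whose tilts encode the prices. As the walk crosses the family, all
ratchets receive their ticks, except that ratchet $k$ is left out in the $k$-th
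of $b$ consecutive slots. So the lowest ratchet that can still advance does so,
by one digit.

Each ratchet has a \emph{reader}, a zig-zag family like those of \cite{RWZ},
which converts the digit into its residue modulo~$3$. A non-zero residue switches
on the resets of all lower ratchets. When the residue returns to $0$, the resets
run down slowly, and meanwhile they draw the guards back to the start. The
residue also selects which of three clocks runs forward, while the other two
rewind.

The components enter the objective function on decreasing scales, in the order
ratchet $b$, reader $b$, \dots, ratchet $1$, reader $1$, clocks. As in a deformed
product, each of them can dictate the prices of the next. The ticks are the only
influence in the opposite direction. They are very weak, and we choose $K$ so
large that the forward drift of the guards is weaker still.

\subsection{The algebraic construction}

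Let $b\ge1$, let $m$ be a positive multiple of~$3$, and set
\begin{gather*}
  G=1000\,bm,\qquad L=100\,G,\qquad W=4(b+m)L,\qquad N=W+2bL,\\
  \eps=\frac1{100N},\qquad K=\eps^{-2b-1}.
\end{gather*}
For $1\le k\le b$ we take a ratchet with variables
$\rho_k,y_{k,0},\dots,y_{k,3}$ and function $\Psi_k$, and one more variable
$x_k$. There are three further variables $v_c$, indexed by the residues $c$
modulo~$3$. The space $E$ is given by the equations
\begin{equation}\label{eq:E}
  y_{k,0}+y_{k,1}+y_{k,2}+y_{k,3}=1+\eps x_k\qquad(1\le k\le b),
\end{equation}
so its dimension is $D=5b+3$.

\subsubsection*{The readers}
The numbers $\theta_f=(2f-1)/4$, for $1\le f\le2m+4$, cut the real line into
pieces, which we number $0,\dots,2m+4$ from left to right. Piece $2w$ contains
$[w-\frac14,w+\frac14]$. Let $g$ and $g^0,g^1,g^2$ be the continuous functions
that are affine on each piece and take the following constant values on
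piece~$2w$:
\[
g=\begin{cases}-1&\text{if }w\equiv0,\\ m+1&\text{if }w\equiv1,\\
m+2&\text{if }w\equiv2,\end{cases}
\qquad\qquad
g^c=\begin{cases}1&\text{if }w\equiv c,\\
-\frac1{1000}&\text{otherwise.}\end{cases}
\]
All congruences are modulo~$3$. Note that $g$ fixes $-1$, $m+1$ and $m+2$. For
real $q$ define the linear forms
\[
\Gamma_1(q)=\sum_cg^c(q)\,v_c\qquad\text{and}\qquad
\Gamma_k(q)=g(q)\,y_{k-1,0}\quad(k\ge2).
\]
We write $g_j$, $g^c_j$, $\Gamma_{k,j}$ for the affine functions of $q$ that
agree with $g$, $g^c$, $\Gamma_k$ on piece~$j$, and $\Gamma'_{k,j}$ for the
derivative of $\Gamma_{k,j}$ with respect to~$q$. \emph{Reader $k$} is the family
\[
\xi^{\rm read}_{k,j}=x_k-j-\eps\,\Gamma'_{k,j}\qquad(0\le j\le2m+4).
\]
It comes with the function
\[
\chi_k=\eps\,\Gamma_k(\theta_1)-\theta_1x_k
-\tfrac12\sum_{j=1}^{2m+3}\max(\xi^{\rm read}_{k,j},0).
\]

\subsubsection*{The clocks}
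\emph{Slot $k$} consists of the integers $j$ with $W+2(k-1)L\le j<W+2kL$. Let
$\alpha_{k,i}(j)=1$ if $\lfloor j/(10G)\rfloor\equiv i$ and $j$ is not in slot
$k$, and let $\alpha_{k,i}(j)=0$ otherwise. \emph{Clock $c$} is the family
\[
\xi^{\rm clock}_{c,j}=v_c-j+\frac{30}K\sum_{k=1}^b\sum_{i=1}^3
\eps^{-2k}\alpha_{k,i}(j)\,y_{k,i}\qquad(0\le j\le N).
\]
Finally, the function to be maximized is
\[
\Phi=\sum_{k=1}^b\big(\eps^{-2k}\Psi_k+\eps^{-2k+1}\chi_k\big)-\eps^{-2b}y_{b,0}.
\]

\begin{lem}\label{lem:isgrid}
  These $5b+3$ families form a grid in $E$, and $\Phi$ is a grid function.
\end{lem}

\begin{proof}
  The box contains the point with $x_k=y_{k,0}=0$, $v_c=1$, and all other
  coordinates equal to~$\frac13$. Consider any point of the box. Since
  $\Gamma'_{k,0}=\Gamma'_{k,2m+4}=0$, we have $0\le x_k\le2m+4$, so the right-hand
  side of \eqref{eq:E} lies in $[1,2]$. The inequalities of ratchet $k$ then give
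  $0\le y_{k,i}\le2$ and $0<\rho_k\le2K^m$. In particular, guards and resets are
  ordered correctly.

  The last term of $\xi^{\rm clock}_{c,j}$ lies between $0$ and
  $60b\eps\le\frac14$. So the clocks are ordered correctly, and $|v_c|\le N$. The
  slopes of $g$ are at most $2(m+3)$ in absolute value, and those of $g^c$ at
  most~$3$. Hence $|\eps\Gamma'_{k,j}|\le\eps\max(4(m+3),9N)<\frac14$, and the
  readers are ordered correctly as well. The $\Psi_k$ and $\chi_k$ have the form
  \eqref{eq:gridfn}, and therefore so does~$\Phi$.
\end{proof}

The next lemma determines the signs of all gains. After it we shall not need the
coordinates any more.

\begin{lem}\label{lem:prices}
  Consider a state in which reader $k$ has position $j_k$ and clock $c$ has
  position $n_c$. There are numbers $\sigma_{k,i},u_k,F_k,a_c$ with
  $|\sigma_{k,i}|\le\frac1{100}$, such that $F_k$ is the value \eqref{eq:F} of
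  ratchet $k$ for the prices $\sigma_{k,1},\sigma_{k,2},\sigma_{k,3},u_k$, and
  \begin{gather}
    u_b=-1,\qquad u_{k-1}=g_{j_k}(F_k)\quad(k\ge2),\qquad a_c=g^c_{j_1}(F_1),
    \label{eq:forward}\\
    \sigma_{k,i}=-\frac{30}K\sum_c\alpha_{k,i}(n_c)\,a_c .\label{eq:back}
  \end{gather}
  With these prices every ratchet obeys \eqref{eq:rule}. The gain of an up-move
  has the sign of $F_k-\theta_f$ for reader $k$ between the positions $f-1$ and
  $f$, and it has the sign of $a_c$ for clock~$c$. For down-moves the signs are
  opposite.
\end{lem}

\begin{proof}
  Start with any $\sigma\in[-\frac1{100},\frac1{100}]^{3b}$, and compute
  $u_b,F_b,u_{b-1},\dots,F_1$ and the $a_c$ from \eqref{eq:F}
  and~\eqref{eq:forward}. If $|u_k|\le A$ with $A\ge m+2$, then $|F_k|\le A$. So
  $|g_j(F_k)|$ and $|g^c_j(F_k)|$ are at most $A+2(m+3)\cdot2A\le9mA$ for
  all~$j$. Hence $|a_c|\le(9m)^{b+1}$, and the right-hand side of \eqref{eq:back}
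  has absolute value at most $90(9m)^{b+1}/K\le\frac1{100}$. Thus we have an
  affine map of the cube into itself. Any fixed point gives the required numbers.

  Regard these numbers as constants. For ratchet $k$ take the functions
  $\Lambda_{k,0},\dots,\Lambda_{k,3}$ of Section~\ref{sec:ratchet}, and put
  \[
  \Lambda^{\rm read}_k=\chi_k+F_kx_k-\eps\,\Gamma_{k,j_k}(F_k),\qquad
  \Lambda_c^{\rm clock}=a_c\,\xi^{\rm clock}_{c,n_c}.
  \]
  We claim that on the box
  \begin{equation}\label{eq:lagrange}
    \Phi=\text{const}+\sum_{k=1}^b\Big(\eps^{-2k}\sum_{i=0}^3\Lambda_{k,i}
    +\eps^{-2k+1}\Lambda_k^{\rm read}\Big)+\sum_c\Lambda^{\rm clock}_c .
  \end{equation}
  Indeed, by \eqref{eq:sum} and \eqref{eq:E}, ratchet $k$ contributes
  \[
  \eps^{-2k}\Big(\Psi_k+\sum_{i=1}^3\sigma_{k,i}y_{k,i}+u_ky_{k,0}
  -F_k-\eps F_kx_k\Big)
  \]
  to the right-hand side. The term with $x_k$ cancels against reader~$k$. By
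  \eqref{eq:forward}, the term with $u_k$ cancels against reader $k+1$ if $k<b$,
  and for $k=b$ it is the last term of~$\Phi$. The terms $a_cv_c$ of the clocks
  cancel against reader~$1$. By \eqref{eq:back}, the other non-constant terms of
  the clocks cancel the terms with $\sigma_{k,i}$. This proves
  \eqref{eq:lagrange}.

  Between the hyperplanes $f-1$ and $f$ of reader $k$ we have
  $\chi_k=-\theta_fx_k+\eps\Gamma_k(\theta_f)+\text{const}$. If
  $j_k\in\{f-1,f\}$, then $\theta_f$ is an endpoint of piece $j_k$. So in this
  region
  \[
  \Lambda_k^{\rm read}=(F_k-\theta_f)\,\xi^{\rm read}_{k,j_k}+\text{const}.
  \]
  Thus, within the box, each $\Lambda$ in \eqref{eq:lagrange} is constant on the
  current hyperplane of its own family. During a move only the $\Lambda$ of the
  moving family changes, and it changes with the stated sign.
\end{proof}

In particular, suppose that $|F_k-w|<\frac14$ for an integer $w$ with
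$-1\le w\le m+2$. Then each turn takes reader $k$ one step closer to the position
$2\max(w,0)$, where it stays. In that position it transmits $u_{k-1}=g(w)$ if
$k\ge2$, and $a_c=g^c(w)$ if $k=1$.

\subsection{The walk}

Let $Q$ be the word that lists, for $k=b,b-1,\dots,1$, first reset $k$ once and
then reader $k$ exactly $2m+4$ times. Its length is $b(2m+5)\le G/3$.

A state \emph{opens a round} with \emph{leader} $J\in\{1,\dots,b\}$ and
\emph{phase} $c$ if the following holds.
\begin{enumerate}
\item[(O1)] Each ratchet $k\ge J$ shows a digit $w_k$, with all offsets at most
  $12G$, and $w_J\equiv c$. For $k>J$ we have $w_k\equiv0$, and reader $k$ is at
  position $2w_k$.
\item[(O2)] If $c=0$, then the resets $k<J$ are at their top position $2mL$.
\item[(O3)] Clock $c$ is at position $0$, and the position of clock $c+1$ is at
  most $N/2$.
\end{enumerate}
If $c\ne0$, let $J'=J$. If $c=0$, put $w_k=0$ for $k<J$, and let $J'$ be the
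smallest $k$ with $w_k<m$, if there is one.

\begin{lem}\label{lem:round}
  Suppose that the schedule is fair from time $0$ and from the time of each
  pivot, and that at one of these times the state opens a round. Then at least
  $W$ further pivots occur. If $J'$ exists, then after at least $W$ pivots the
  state opens a round with leader $J'$ and phase $c+1$, in which ratchet $J'$
  shows $w_{J'}+1$ and each ratchet $k>J'$ shows~$w_k$.
\end{lem}

\begin{proof}
  Let $u^*=g(c)$, which is one of $-1$, $m+1$, $m+2$.

  \smallskip\noindent\emph{Step 1: The readers settle.}
  Consider the interval given by (F2). During it no position changes by more
  than~$G$. By downward induction on $k\ge J$ and Lemma~\ref{lem:ratchet}(a,d),
  we have $u_k=-1$ throughout, ratchet $k$ keeps showing $w_k$ with offsets at
  most $13G<L$, and for $k>J$ reader $k$ stays at $2w_k$. Reader $J$ has arrived
  at $2w_J$ once its part of $Q$ has been played. If $J>1$, then $u_{J-1}=u^*$
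  from this time on.

  Now let $k<J$, and suppose that $u_k=u^*$ from the time when the part of $Q$
  for reader $k+1$ has been played. After its next turn, reset $k$ is on, and it
  stays on for the rest of the interval. For $c\ne0$ this holds because it can
  only move up, and for $c=0$ because it started at $2mL>G$. So
  $|F_k-u^*|<\frac14$, and after $2m+4$ further turns reader $k$ rests at
  $2\max(u^*,0)$. If $k>1$, it transmits $u_{k-1}=g(u^*)=u^*$ from then on.

  Let $\tau$ be the time of the last pivot in this interval, or its beginning if
  there is no pivot. At time $\tau$ all readers are in the positions just
  described. In particular, reader $1$ is at $2w$ for some $w\equiv c$. The
  position of clock $c$ is at most~$G$.

  \smallskip\noindent\emph{Step 2: The readers stay settled.}
  Let $\tau'\le\infty$ be the first time after $\tau$ at which a ratchet that
  shows a digit changes this digit. From here on we consider only times up
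  to~$\tau'$. We claim that no reader moves, and argue by downward induction. For
  $k\ge J$ this is Lemma~\ref{lem:ratchet}(a,d). If $k<J$ and $c\ne0$, then reset
  $k$ only moves up, so $F_k$ stays within $\frac14$ of~$u^*$.

  If $k<J$ and $c=0$, then reset $k$ moves down at each turn until it is off, and
  meanwhile each turn moves a guard down unless it is at~$0$. Before the move
  that switches it off, the reset has had at least $2mL-G-1$ turns since~$\tau$.
  By (F1) each guard has had at least $mL$ turns by then, so it is at
  position~$0$. Hence ratchet $k$ passes from $|F_k+1|<\frac14$ directly to
  showing the digit $0$ with offsets~$0$, and reader $k$ stays at~$0$.

  Consequently $a_c=1$, while the other two clocks have the price
  $-\frac1{1000}$. So clock $c$ moves up at each turn and the other two move
  down, as far as their ranges permit. By \eqref{eq:back}, each $\sigma_{k,i}$ is
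  within $\frac1{4K}$ of $-\frac{30}K\alpha_{k,i}(n_c)$.

  \smallskip\noindent\emph{Step 3: The ticks hold the ratchets.}
  Consider a ratchet $k$ that shows a digit less than $m$. We follow it from time
  $\tau$ if $k\ge J$, and from the pivot that switches its reset off if $k<J$,
  for as long as clock $c$ has not reached slot~$k$. For guard $i$, the positions
  of clock $c$ before this slot fall alternately into \emph{blocks} of length
  $10G$, where $\alpha_{k,i}=1$, and \emph{gaps} of length $20G$, where
  $\alpha_{k,i}=0$. By (F1) the guard has at most $12G$ turns while the clock
  crosses a block or a part of one, and at least $17G$ turns while the clock
  crosses a whole gap. As long as all offsets are less than $L$,
  Lemma~\ref{lem:ratchet}(a,c) shows that each turn in a gap moves the guard
  down, or leaves it at offset~$0$.

  Let $o_\nu$ be the offset of the guard at the beginning of the $\nu$-th block,
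  where the first block may be incomplete. Then
  \[
  o_1\le13G\qquad\text{and}\qquad o_{\nu+1}\le\max(o_\nu-5G,\,0).
  \]
  So all offsets do remain at most $25G<L$, and the digit does not change. We
  have $o_\nu=0$ for $\nu\ge4$, and for all $\nu$ if $k<J$. Thus the offsets are
  at most $12G$ whenever the position of the clock is at least $111G$.

  \smallskip\noindent\emph{Step 4: One digit advances.}
  A ratchet that shows $m$ cannot move. So by Step~3, clock $c$ reaches the
  position $W$ before time $\tau'$, and this takes at least $W$ pivots. By (F1),
  every family has by then had at least $(W-2G)/1.1\ge0.9\,W$ turns since~$\tau$.
  We have $0.9\,W\ge2mL$. So the resets $k<J$ are off if $c=0$, and at their top
  positions if $c\ne0$. Since $N\le1.5\,W$, we also have $0.9\,W\ge N/2+G$. So
  clock $c+1$ is at position $0$, and the position of clock $c+2$ is at most
  $N/2$. These statements remain true up to time~$\tau'$.

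  Suppose that $J'$ exists. Each ratchet $k<J'$ now either shows $m$ or has its
  reset on. So by Step~3 the clock reaches slot $J'$ before time~$\tau'$. While
  it is in this slot, Lemma~\ref{lem:ratchet}(a,b) shows that each turn moves a
  guard of ratchet $J'$ up, until the guard stops at offset~$L$. By (F1) each of
  these guards has at least $(2L-1-G)/1.1\ge L$ turns before the clock leaves the
  slot. So ratchet $J'$ comes to show $w_{J'}+1$, with offsets $0$, while the
  clock is still in slot $J'$. This is the time~$\tau'$. Step~3 applies to the
  ratchets $k>J'$ up to this time, which gives (O1) for the new round. Conditions
  (O2) and (O3) were verified in the previous paragraph.
\end{proof}

We can now collect the properties of the construction, and thereby prove
Theorem~\ref{thm:main}.

\begin{thm}\label{thm:summary}
  Let $b\ge1$, and let $m$ be a positive multiple of~$3$. The grid above has
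  $5b+3$ families, with $\sum_t(N_t+3)\le2.4\cdot10^6(bm)^2$. On the
  corresponding $(10b+6)$-polytope, and on the corresponding
  $(5b+4)$-dimensional dual zonotope, \RE\ started at the state with all
  positions $0$ takes at least
  \[
  T=\Big(\frac m3+1\Big)^bW\ \ge\ 4\cdot10^5\,bm^2\Big(\frac m3+1\Big)^b
  \]
  pivots, with probability at least $1-e^{-15bm}$.
\end{thm}

\begin{proof}
  We have $\sum_t(N_t+3)=b(5mL+2m+19)+3(N+3)\le24\,bmL$, as claimed.

  The starting state opens a round with leader $1$ and phase~$0$. Suppose that
  the schedule is fair from time $0$ and from each pivot. By
  Lemma~\ref{lem:round}, three consecutive rounds of phases $0,1,2$ increase the
  lowest digit that is less than $m$ by~$3$, and the next round of phase $0$ sets
  the digits below it to~$0$. So in the rounds of phase $0$ the vector
  $(w_b,\dots,w_1)$ runs through all of $\{0,3,\dots,m\}^b$, in lexicographic
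  order. This takes at least $T$ pivots.

  Hence, if there are fewer than $T$ pivots, then the schedule is unfair from
  time $0$ or from one of the first $T-1$ pivots. By Lemma~\ref{lem:fair} this
  has probability at most $TD^2\,1.05^{-G/2}$. Since $bm\ge3$ and $D\le3bm$,
  \[
  TD^2\le7.2\cdot10^6(bm)^4e^{bm/3}\le e^{9bm},\qquad\text{while}\qquad
  1.05^{-G/2}\le e^{-24bm}.\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:poly}$^*$]
  Take $b=\lfloor(d-6)/10\rfloor$ for the polytope, and $b=\lfloor(d-4)/5\rfloor$
  for the dual zonotope. In both cases $1\le b\le d/5$. Let
  $m=3\lfloor\sqrt n/(4800\,b)\rfloor$. Then $m\ge3$ and
  \[
  \frac{\sqrt n}{3200}\le bm\le\frac{\sqrt n}{1600},\qquad
  \frac m3+1\ge\Big(\frac n{Cd^2}\Big)^{1/2},\qquad
  W\ge\frac n{26\,b}\ge\frac n{Cd^2}.
  \]
  So Theorem~\ref{thm:summary} uses at most $\frac{15}{16}n$ facets or zones, and
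  it yields
  \[
  (n/Cd^2)^{1+b/2}
  \]
  pivots with probability at least $1-e^{-\sqrt n/250}$. The exponent exceeds
  $d/20$ in the first case, and $d/10$ in the second. All coefficients of the
  grid and of $\Phi$ are rational numbers with $O(bm\log n)$ bits, so
  Lemma~\ref{lem:real} gives the bound on the encoding length.

  It remains to reach dimension exactly~$d$. For the polytope, take the product
  with a cube of dimension at most $9$, and start at the optimal vertex of that
  cube. For the dual zonotope, add at most four new coordinates $s$ to the grid,
  each with the family $s,\,s-1$, and subtract them from~$\Phi$. These families
  start at position $0$ and never move.
\end{proof}

\begin{rem}
  Randomness enters the proof only through (F1) and (F2). So the same bounds hold
  for every fair schedule, for instance for the deterministic rule that serves
  the families in cyclic order.

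  We have not determined the exact exponent. For polytopes of fixed dimension it
  lies between $1+\frac12\lfloor\frac{d-6}{10}\rfloor$ and
  $\lfloor\frac d2\rfloor$, and for dual zonotopes between
  $1+\frac12\lfloor\frac{d-4}5\rfloor$ and $d-1$. Our construction does not
  decide whether \RE\ is linear on polytopes of dimensions $4$ to~$15$.
\end{rem}

\end{document}
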